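\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]

\begin{document}
\title[Positive $Q$-curvature in dimension five]
{Positive scalar curvature and positive $Q$-curvature on all simply connected five-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that every closed simply connected five-manifold carries a metric of positive scalar curvature and constant positive $Q$-curvature, and a metric of positive scalar curvature and constant positive $\sigma_2$-curvature. Both statements follow from the existence, for every $\varepsilon>0$, of a metric with $Rc_g<(\frac14+\varepsilon)S_gg$. The main step is to construct metrics with arbitrarily pinched positive Ricci curvature on every indecomposable manifold in Barden's classification. This includes the non-spin rational homology spheres which have no Sasakian structure.
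\end{abstract}

\maketitle

Let $(M,g)$ be a closed Riemannian manifold of dimension five, with Ricci curvature $Rc_g$ and scalar curvature $S_g$. We let $\Delta_g=-\hbox{div}_g\nabla$ and
$$J_g=\frac18S_g\,,\qquad Sch_g=\frac13\left(Rc_g-J_gg\right),\qquad \sigma_2(g)=\frac12\left(J_g^2-|Sch_g|^2\right).$$
Branson's $Q$-curvature and the Paneitz operator are given by
\begin{equation}\label{DefP}
\begin{split}
&Q_g=\Delta_gJ_g-2|Sch_g|^2+\frac52J_g^2\,,\\
&P_gu=\Delta_g^2u-\hbox{div}_g(A_gdu)+\frac12Q_gu\,,
\end{split}
\end{equation}
where $A_g=3J_gg-4Sch_g$. Up to scaling, the conformal metrics $u^4g$ of constant positive $Q$-curvature correspond to the positive solutions of
\begin{equation}\label{CritEqt}
P_gu=u^9\,.
\end{equation}

The theory of \eqref{CritEqt} rests on positivity assumptions. For their five-dimensional positive mass theorem, Hebey and Robert \cite{HebRob} need the Yamabe invariant and the Green's function of $P_g$ to be positive. They point out that this leads to the problem of finding manifolds with these properties. Their manifolds are conformally flat, so the sphere is the only simply connected example.

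Gursky and Malchiodi \cite{GurMal} and Hang and Yang \cite{HanYan} later removed conformal flatness from the existence theory. When $S_g>0$ and $Q_g>0$, the operator $P_g$ is coercive, its Green's function is positive, and \eqref{CritEqt} has a positive solution. Compactness of the set of solutions in this setting is due to G.~Li \cite{GLi} and to Y.Y.~Li and Xiong \cite{LiXio}. Recently M.~Li \cite{MLi}, completing the work of Gursky, Hang and Lin \cite{GurHanLin}, characterized the conformal classes which contain such a metric. The $\sigma_2$-Yamabe problem is in a similar position: it is solvable in any conformal class containing a metric with $S_g>0$ and $\sigma_2(g)>0$, see Sheng, Trudinger and Wang \cite{SheTruWan}. These results do not say to which manifolds they apply. We are concerned with the following.

\medskip\noindent{\bf Questions:} (Q1) {\it which five-manifolds carry a metric with $S_g>0$ and $Q_g>0$?}

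\noindent (Q2) {\it which five-manifolds carry a metric with $S_g>0$ and $\sigma_2(g)>0$?}

\medskip\noindent In dimension four, either condition forces the strict Hitchin--Thorpe inequality $2\chi>3|\tau|$. It therefore excludes infinitely many simply connected manifolds of positive scalar curvature. Our first theorem shows that no simply connected manifold is excluded in dimension five.

\begin{thm}\label{MainThm} Every closed simply connected smooth five-manifold $M$ carries a metric $g$ with the following properties:

(i) $S_g>0$ and $Q_g$ is a positive constant,

(ii) $P_g$ is coercive and its Green's function is positive,

(iii) $g$ is conformal to a metric with positive scalar curvature and $\sigma_2\equiv1$.

\noindent If $M$ is not diffeomorphic to $S^5$, the set of all positive solutions of \eqref{CritEqt} is compact in $C^4(M)$.
\end{thm}

For the scalar curvature alone, Gromov and Lawson \cite{GroLaw} obtain the corresponding result by surgeries of codimension at least three. Their necks are not available here, since $Q<0$ on $S^2\times\mathbb{R}^3$, and $\sigma_2<0$ even on $S^3\times\mathbb{R}^2$. For $\sigma_2$, the surgery theorem of Botvinnik and Labbi \cite{BotLab} requires codimension five, which in our dimension allows only connected sums. We deduce Theorem \ref{MainThm} from a pointwise statement on the Ricci curvature.

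\begin{thm}\label{PinchThm} Let $M$ be a closed simply connected smooth five-manifold. For every $\varepsilon>0$ there is a metric $g$ on $M$ such that $S_g>0$ and
\begin{equation}\label{Pinch}
Rc_g<\left(\frac14+\varepsilon\right)S_gg
\end{equation}
in the sense of bilinear forms.
\end{thm}

The constant $\frac14$ is that of the cylinder $S^4\times\mathbb{R}$. By a theorem of Hoelzel \cite{Hoe}, condition \eqref{Pinch} is preserved by connected sums. It remains to deal with the indecomposable manifolds, and we recall their classification by Smale \cite{Sma} and Barden \cite{Bar}.

A closed simply connected five-manifold is determined up to diffeomorphism by $H_2(M;\mathbb{Z})$ together with the homomorphism $w_2:H_2(M;\mathbb{Z})\to\mathbb{Z}_2$. The torsion subgroup of $H_2(M;\mathbb{Z})$ has the form $T\oplus T$ or $T\oplus T\oplus\mathbb{Z}_2$. Every such manifold is a connected sum of manifolds from the following list:

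\smallskip (a) $S^5$, $S^2\times S^3$, $SU(3)/SO(3)$, and the nontrivial $S^3$-bundle over $S^2$,

(b) the spin manifolds $M_k$ with $H_2=\mathbb{Z}_k\oplus\mathbb{Z}_k$, where $k$ is a prime power,

(c) the non-spin manifolds $X_j$ with $H_2=\mathbb{Z}_{2^j}\oplus\mathbb{Z}_{2^j}$, where $j\ge2$.

\smallskip\noindent The manifolds in (a) have Einstein metrics of positive scalar curvature. For the last one this is due to Hashimoto, Sakaguchi and Yasui \cite{HasSakYas}. Sasakian geometry provides Einstein metrics on manifolds in (b), see Boyer and Galicki \cite{BoyGal}. The difficulty lies in (c). By Koll\'ar \cite{Kol}, these manifolds have no circle action without fixed points, and hence no Sasakian structure. We show that they still come arbitrarily close to being Einstein, in the following sense.

\begin{defi} A metric $g$ in dimension five is {\rm $\varepsilon$-Einstein} if
$$\left|Rc_g-\frac15S_gg\right|<\varepsilon S_g$$
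at every point. In particular $S_g>0$.
\end{defi}

\begin{thm}\label{BlockThm} Each manifold in (a), (b), (c) carries an $\varepsilon$-Einstein metric for every $\varepsilon>0$.
\end{thm}

Case (c) is the essential new content of the paper. Once it is known, Theorems \ref{MainThm} and \ref{PinchThm} follow by short arguments from the results quoted above. We do not know whether the $X_j$ carry Einstein metrics. Our arguments say nothing about higher dimensions, and they leave (Q1) and (Q2) open for manifolds such as $S^2\times T^3$.

\medskip We prove Theorem \ref{BlockThm} by a Kummer construction. A quotient of the round sphere $S^5$ has three singular circles. We replace each of them by a Gibbons--Hawking space \cite{GibHaw} whose centers are permuted cyclically as one travels along the circle. This monodromy produces the torsion in $H_2$. To reach the non-spin manifolds we resolve one of the circles in two steps, and use the fact that the second step can be made with either orientation.

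Several of the ingredients come from earlier work. Sung \cite{Sun} resolved circles of $A_1$ singularities to obtain almost Ricci-flat five-manifolds. Brendle and Kapouleas \cite{BreKap} glued Eguchi--Hanson spaces of both orientations in dimension four. Infinitesimal Einstein deformations of ALE spaces with quadratic growth appear in Biquard \cite{Biq} and Biquard and Rollin \cite{BiqRol}. We use a five-dimensional version of such a deformation, with a large amplitude, to dominate the gluing error.

\medskip The paper is organized as follows. Section \ref{Models} describes the model spaces and solves the linearized equation on them. The gluing estimates are in Section \ref{Gluing}. Theorem \ref{BlockThm} is proved in Section \ref{ProofBlock}, and Theorems \ref{MainThm} and \ref{PinchThm} in Section \ref{ProofMain}.

\section{The model spaces}\label{Models}

Let $l\ge2$, $\mu\in\{1,2\}$ and $m=l\mu$. Let $p_1,\dots,p_m$ be the $l$-th roots of unity in the plane $\{x_3=0\}$ of $\mathbb{R}^3$, each repeated $\mu$ times. We set
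$$V=\frac12\sum_{i=1}^m\frac1{|x-p_i|}\,,\qquad \varphi=\sum_{i=1}^m|x-p_i|\,.$$
Let $\alpha$ be a connection with $d\alpha=\star dV$ on a circle bundle over $\mathbb{R}^3\backslash\{p_1,\dots,p_m\}$, and let $F=F_{l,\mu}$ be the completion of the total space for the metric
$$h=V|dx|^2+V^{-1}\alpha^2\,.$$
By \cite{GibHaw}, $(F,h)$ is a hyperk\"ahler orbifold, and so it is Ricci-flat. It is smooth if $\mu=1$, and has $l$ singular points modelled on $\mathbb{R}^4/\pm1$ if $\mu=2$. The space $F_{2,1}$ is the Eguchi--Hanson space. One of the parallel complex structures is given by $Idx_1=dx_2$ and $Idx_3=V^{-1}\alpha$. Its K\"ahler form is
$$\omega=Vdx_1\wedge dx_2+dx_3\wedge\alpha\,.$$
The base of the circle bundle is simply connected. Hence the rotation of angle $2\pi/l$ about the $x_3$-axis lifts to a bundle map preserving $\alpha$. We fix such a lift $f$. It is an isometry of $F$ which preserves $I$ and $\varphi$.

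The same formulas with $V_0=m/(2|x|)$ in place of $V$ give a connection $\alpha_0$ and the flat hyperk\"ahler cone $C_m=\mathbb{C}^2/\mathbb{Z}_m$. Here $\mathbb{Z}_m$ acts by $\hbox{diag}(\zeta,\zeta^{-1})$ and $I$ is the standard complex structure. We denote the flat metric by $\xi$ and the distance to the vertex by $\rho=\sqrt{2m|x|}$. The lifts to $C_m$ of the rotations about the $x_3$-axis form the two-torus $\mathbb{T}$ induced by the diagonal unitary matrices. We write $T=O'(\rho^a)$ if $|\nabla^jT|\le C_j\rho^{a-j}$ for all $j\ge0$.

\begin{lem}\label{Lem1} The complement of a compact subset of $F$ can be identified with $\{\rho>\rho_0\}\subset C_m$ in such a way that $f$ acts there as an element of $\mathbb{T}$, and
\begin{equation}\label{Asympt}
h-\xi=O'(\rho^{-4})\,,\qquad\varphi-\frac12\rho^2=O'(\rho^{-2})\,.
\end{equation}
The function $\varphi$ is smooth on $F$ and satisfies
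\begin{equation}\label{Potential}
\Delta_h\varphi=-4\,,\qquad dId\varphi=2\omega\,.
\end{equation}
For every Killing field $Z_0$ in the Lie algebra of $\mathbb{T}$ there is an $f$-invariant vector field $Z$ on $F$ such that $Z-Z_0=O'(\rho^{-3})$ and $dZ^\flat$ is coclosed.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem1}] Since $\sum p_i=0$, the closed form $\sigma=\star d(V-V_0)$ is $O(|x|^{-4})$, with the corresponding bounds on its derivatives. Let $D_\lambda$ be the dilation of $\mathbb{R}^3$ by $\lambda$. For $|x|>2$ we define
$$\beta=-\int_1^\infty D_\lambda^\star(\iota_x\sigma)\frac{d\lambda}\lambda\,.$$
Then $d\beta=\sigma$, $\beta=O(|x|^{-3})$, and $\beta$ is invariant under the rotation of angle $2\pi/l$. The connections $\alpha$ and $\alpha_0+\beta$ have the same curvature on the simply connected set $\{|x|>2\}$, so we can identify them. The map $f$ then preserves $\alpha_0$, and therefore acts as an element of $\mathbb{T}$. The estimates \eqref{Asympt} follow from $V/V_0=1+O(|x|^{-2})$, $V^{-1}\beta=O(|x|^{-2})$ and $\varphi=m|x|+O(|x|^{-1})$. In the same way, the complex structures of $F$ and $C_m$ differ by $O'(\rho^{-4})$.

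We write $\varphi_i$ and $V_i$ for the partial derivatives in $\mathbb{R}^3$. We have $\sum\varphi_{ii}=4V$, which means that $\Delta_h\varphi=-4$ away from the centers. Being locally bounded, $\varphi$ is smooth across them. All the centers lie in $\{x_3=0\}$, so $\varphi_3=2x_3V$ and
$$Id\varphi=\varphi_1dx_2-\varphi_2dx_1+2x_3\alpha\,.$$
We differentiate this identity and use that
$$\varphi_{13}=2x_3V_1\,,\qquad\varphi_{23}=2x_3V_2\,,\qquad\varphi_{11}+\varphi_{22}=2V-2x_3V_3\,.$$
The terms containing derivatives of $V$ cancel against $2x_3\star dV$, and we get $dId\varphi=2\omega$.

Let $Z_1$ be the vector field dual to $Id\varphi$, and let $Z_2$ be the generator of the circle action. Both are $f$-invariant. The form $dZ_1^\flat=2\omega$ is parallel. The form $dZ_2^\flat$ is coclosed because $Z_2$ is a Killing field of a Ricci-flat metric. Up to $O'(\rho^{-3})$, the fields $Z_1$ and $Z_2$ coincide with the corresponding fields on $C_m$, and those span the Lie algebra of $\mathbb{T}$. We take for $Z$ a linear combination of $Z_1$ and $Z_2$.
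\end{proof}

From now on $\rho$ is extended to a smooth $f$-invariant function $\rho\ge1$ on $F$, with $\rho\le\rho_0$ on the compact set of Lemma \ref{Lem1}. We denote by $Rc'_G$ the linearization of the Ricci curvature at a metric $G$.

\begin{lem}\label{Lem2} Let $G=h+dt^2$ on $F\times\mathbb{R}$. For every $\delta>0$ there is an $f$-invariant symmetric $2$-tensor $B=O'(\rho^2)$ on $F$ such that $K=B-\frac12\varphi\,dt^2$ satisfies
$$\left|Rc'_G(K)-G\right|_G\le\delta$$
at every point.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem2}] By \eqref{Asympt} and \eqref{Potential},
$$\Delta_h\varphi^2=-12\varphi-e\,,\qquad\hbox{where}\quad e=2|\nabla\varphi|^2-4\varphi=O'(\rho^{-2})\,.$$
Let $\chi_R$ be a function of $\rho/R$ which equals $1$ for $\rho\le R$ and $0$ for $\rho\ge2R$. Let $w$ be the solution of $\Delta_hw=\chi_Re$ which tends to zero at infinity. It is given by the Green's function of the ALE orbifold $F$. By uniqueness $w$ is $f$-invariant. It is harmonic outside a compact set, so $w=O'(1)$. The function $\Phi=-(\varphi^2+w)/12$ is thus $O'(\rho^4)$, and
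$$\Delta_h\Phi=\varphi+\frac1{12}(1-\chi_R)e\,.$$
The Hessian of the last term is $O(R^{-4})$, uniformly in $F$.

For a symmetric $2$-tensor $T$, let $T^{1,1}=\frac12\left(T+T(I\cdot,I\cdot)\right)$. The second identity in \eqref{Potential} says that $(\nabla^2\varphi)^{1,1}=h$. The variation $dId\Phi$ of the K\"ahler form corresponds to the variation $2(\nabla^2\Phi)^{1,1}$ of the metric. It changes the logarithm of the volume form by $-\Delta_h\Phi$, and hence the Ricci form by $\frac12dId\Delta_h\Phi$. It follows that
$$Rc'_G\left(3(\nabla^2\Phi)^{1,1}\right)=\frac32\left(\nabla^2\Delta_h\Phi\right)^{1,1}=\frac32h+O(R^{-4})\,.$$
For a function $\psi$ on $F$, the formulas for conformal changes and for warped products give
$$Rc'_G(2\psi h)=-2\nabla^2\psi+(\Delta_h\psi)h\,,\qquad Rc'_G(2\psi\,dt^2)=-\nabla^2\psi+(\Delta_h\psi)dt^2\,.$$
In particular
$$Rc'_G\left(\frac14\varphi h\right)=-\frac14\nabla^2\varphi-\frac12h\,,\qquad Rc'_G\left(-\frac12\varphi\,dt^2\right)=\frac14\nabla^2\varphi+dt^2\,.$$
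Adding the three contributions, we see that $B=3(\nabla^2\Phi)^{1,1}+\frac14\varphi h$ has the required properties when $R$ is large.
\end{proof}

\section{Gluing estimates}\label{Gluing}

Let $(\mathcal{O},g)$ be a compact Riemannian five-orbifold. Let $\gamma$ be a component of its singular set which is a circle, of length $L$. We assume that we are given an isometry between the normal cone at a point of $\gamma$ and $C_m$, for which the normal holonomy $H$ along $\gamma$ belongs to $\mathbb{T}$. We write $m=l\mu$ and let $F=F_{l,\mu}$ be as in Section \ref{Models}.

In an orbifold chart $\gamma$ is the fixed point set of a group of isometries, so it is a geodesic. In Fermi coordinates, a tube around $\gamma$ is the set $\{r<r_0\}$ in the quotient of $\mathbb{R}\times C_m$ by $(t+L,z)\sim(t,Hz)$. Here $r$ is the distance to $\gamma$, and $r_0<1$ is small and fixed. In the tube,
\begin{equation}\label{Fermi}
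g=g_0+q\,,\qquad |\nabla^jq|\le Cr^{2-j}\quad\hbox{for}~j=0,1,2\,,
\end{equation}
where $g_0=dt^2+\xi$. We choose $Z_0$ in the Lie algebra of $\mathbb{T}$ such that $H\exp(LZ_0)=f$, and take $\exp(-tZ_0)z$ as the new coordinate $z$. The identification becomes $(t+L,z)\sim(t,fz)$, and
$$g_0=dt^2+\xi(dz+Z_0dt,dz+Z_0dt)\,.$$
Let $E$ be the mapping torus of $f$, that is, the quotient of $\mathbb{R}\times F$ by $(t+L,y)\sim(t,fy)$. For small $s>0$ we glue $\{\rho<r_0/s\}\subset E$ to $\mathcal{O}\backslash\{r\le s\rho_0\}$ by the map $z=sy$. Up to diffeomorphism the result does not depend on $s$. We say that it is obtained by {\it filling $\gamma$ with $F_{l,\mu}$}.

\begin{prop}\label{GlueProp} Assume that $g$ is $\varepsilon$-Einstein. Then the orbifold obtained by filling $\gamma$ with $F_{l,\mu}$ carries an $\varepsilon$-Einstein metric which is equal to $g$ outside the tube.
\end{prop}

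We split the proof into two lemmas and a final step. Let $Z$ be the vector field associated with $Z_0$ by Lemma \ref{Lem1}. For an $f$-invariant symmetric $2$-tensor $T$ on $F$ we define a tensor on $E$ by
$$\hat T=s^2T(dy+Zdt,dy+Zdt)\,,$$
and we set $G_s=dt^2+\hat h$. We let $r=s\rho$ on $E$ and work in $\{r<r_0\}$. Norms and covariant derivatives are those of $G_s$, and all constants are independent of $s$. Given a weight $w$, we write $T=O_2(w)$ if $|\nabla^jT|\le Cwr^{-j}$ for $j=0,1,2$.

Near any given $t_0$ we can use the flow of $Z$ to choose coordinates in which
\begin{equation}\label{Straight}
G_s=dt^2+s^2h_t\,,\qquad\hat T=s^2T_t\,.
\end{equation}
Here $h_t$ and $T_t$ are the pull-backs of $h$ and $T$ by the flow of $-Z$ at time $t-t_0$. A derivative in $t$ acts as the Lie derivative $-\mathcal{L}_Z$. Since $Z=O'(\rho)$, it preserves the class $O'(\rho^a)$. A unit derivative along the fibres costs a factor $r^{-1}\ge1$. Thus $T=O'(\rho^a)$ implies $\hat T=O_2(\rho^a)$. We also get from Lemma \ref{Lem1} that the curvature of $G_s$ is $O(r^{-2})$, and that
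\begin{equation}\label{GsMinusg0}
G_s-g_0=O_2(\rho^{-4})\quad\hbox{for}~\rho>\rho_0\,.
\end{equation}

Let $G'=G_s+O_2(1)$ be a metric uniformly equivalent to $G_s$. Each term in the second derivative of the Ricci curvature at $G'$ contains either two derivatives or one curvature factor. Hence
\begin{equation}\label{Second}
\left|Rc''_{G'}(T_1,T_2)\right|\le Cw_1w_2r^{-2}\quad\hbox{if}~T_1=O_2(w_1)~\hbox{and}~T_2=O_2(w_2)\,.
\end{equation}
We take $\rho_0$ large and $r_0$ small, so that this applies to all the metrics below.

Let $\chi(\rho)$ be a cutoff function equal to $0$ near $\{\rho\le\rho_0\}$ and to $1$ for $\rho\ge2\rho_0$. Let $\eta(r)$ be a cutoff function equal to $1$ for $r\le r_0/2$ and to $0$ near $\{r\ge r_0\}$. We define
$$g_s=G_s+\chi q\quad\hbox{for}~r\le\frac{r_0}2\,,\qquad g_s=g+\eta\,(G_s-g_0)\quad\hbox{for}~\rho\ge2\rho_0\,.$$
The two formulas agree where both apply, and $g_s=g$ outside the tube.

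\begin{lem}\label{Lem3} In the tube, $Rc_{g_s}=\chi Rc_g+O(\rho^{-4})$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem3}] We first estimate the Ricci curvature of $G_s$ in the coordinates \eqref{Straight}. Let $b=\frac12\partial_th_t$. At $t=t_0$ we have $b=-\frac12\mathcal{L}_Zh$. Since $Z_0$ is a Killing field of $\xi$, both $b$ and $\partial_tb$ are $O'(\rho^{-4})$. The metrics $h_t$ are Ricci-flat. So, with all contractions taken with $h_t$,
\begin{equation*}
\begin{split}
&Rc_{G_s}(\partial_t,\partial_t)=-\partial_t\hbox{Tr}\,b-|b|^2\,,\\
&Rc_{G_s}\big|_{TF}=s^2\left(-\partial_tb+2b^2-(\hbox{Tr}\,b)b\right),\\
&Rc_{G_s}(\partial_t,\cdot)\big|_{TF}=\hbox{div}\,b-d\,\hbox{Tr}\,b\,.
\end{split}
\end{equation*}
The first two expressions have norm $O(\rho^{-4})$. For a general field $Z$ the third would have norm of order $s^{-1}$. But since $h$ is Ricci-flat, it equals $-\frac12\nabla^j(\nabla_jZ_i-\nabla_iZ_j)$, which vanishes because $dZ^\flat$ is coclosed. Hence
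\begin{equation}\label{RcGs}
Rc_{G_s}=O(\rho^{-4})\,.
\end{equation}

For $\rho\le2\rho_0$ we have $\chi q=O_2(r^2)$. So $Rc_{g_s}=O(1)$, which is the claim in that region. For $\rho\ge2\rho_0$ and $r\le r_0/2$ we have $g_s=g_0+q+(G_s-g_0)$. By \eqref{Fermi}, \eqref{GsMinusg0} and \eqref{Second},
$$Rc_{g_s}-Rc_g-Rc_{G_s}+Rc_{g_0}=O(\rho^{-4})\,.$$
We conclude with \eqref{RcGs} and the flatness of $g_0$. For $r_0/2\le r\le r_0$, the difference $g_s-g$ is $O(s^4)$ in $C^2$, and $s^4=O(\rho^{-4})$.
\end{proof}

The error in Lemma \ref{Lem3} is bounded but not small. We dominate it by a correction whose Ricci curvature is close to a large multiple of the metric. Let $\delta>0$, let $B$ be given by Lemma \ref{Lem2}, and let $\hat K=\hat B-\frac12\varphi\,dt^2$. For $\kappa>0$ and $\theta\in(0,1)$ we define
$$\tilde g_s=g_s+\kappa\eta s^2\rho^{-\theta}\hat K\,.$$
The role of the factor $\rho^{-\theta}$ is to make the correction negligible in the region where it is cut off.

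\begin{lem}\label{Lem4} Fix $\delta$, $\theta$ and $\kappa$. As $s\to0$, we have $\tilde g_s-g_s\to0$ uniformly, and
\begin{equation}\label{RcTilde}
Rc_{\tilde g_s}=Rc_{g_s}+\kappa\rho^{-\theta}\left(g_s+\mathcal{E}\right)+o(1)
\end{equation}
uniformly in the tube. Here $|\mathcal{E}|\le\delta+C_\delta\theta$, and $C_\delta$ does not depend on $\theta$, $\kappa$ or $s$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem4}] Let $D=s^2\rho^{-\theta}\hat K$, so that $D=O_2(r^2\rho^{-\theta})$. We use repeatedly that
\begin{equation}\label{Small}
r\rho^{-\theta}=s^\theta r^{1-\theta}\le s^\theta\,.
\end{equation}
This already gives the uniform convergence of $\tilde g_s-g_s$. For $r\ge r_0/2$, both $\rho^{-\theta}$ and the $C^2$-norm of $\eta D$ are $O(s^\theta)$. So \eqref{RcTilde} holds there with $\mathcal{E}=0$.

For $r\le r_0/2$ we have $g_s-G_s=O_2(r^2)$. By \eqref{Second} and \eqref{Small},
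\begin{equation*}
\begin{split}
Rc_{\tilde g_s}&=Rc_{g_s}+\kappa Rc'_{G_s}(D)+O\left((\kappa+\kappa^2)r^2\rho^{-\theta}\right)\\
&=Rc_{g_s}+\kappa Rc'_{G_s}(D)+o(1)\,.
\end{split}
\end{equation*}
We compute $Rc'_{G_s}(D)$ at $t=t_0$ in the coordinates \eqref{Straight}. A term which contains a $t$-derivative of $h_t$ or of $D$ gains a factor $r$ over the other terms. It is therefore $O(r\rho^{-\theta})=o(1)$. The remaining terms are those obtained by freezing the coefficients at $t=t_0$. After the rescaling $t=t_0+s\tau$ they add up to $s^2Rc'_G(\rho^{-\theta}K)$. Here $G=h+d\tau^2$ and $K$ are as in Lemma \ref{Lem2}, and $s^2G=G_s$ at $t=t_0$.

On $F$ we have $|\nabla^j\rho^{-\theta}|\le C\theta\rho^{-\theta-j}$ for $j=1,2$, and $K=O'(\rho^2)$. Hence
$$\left|Rc'_G(\rho^{-\theta}K)-\rho^{-\theta}Rc'_G(K)\right|_G\le C_\delta\theta\rho^{-\theta}\,.$$
Together with Lemma \ref{Lem2}, this gives $Rc'_{G_s}(D)=\rho^{-\theta}(G_s+\mathcal{E})+o(1)$ with $|\mathcal{E}|\le\delta+C_\delta\theta$. Finally $\rho^{-\theta}(G_s-g_s)=o(1)$ by \eqref{Small}, and \eqref{RcTilde} follows.
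\end{proof}

\begin{proof}[Proof of Proposition \ref{GlueProp}] For a metric $g'$ and a symmetric $2$-tensor $T$, let
$$N_{g'}(T)=\varepsilon\,\hbox{Tr}_{g'}T-\left|T-\frac15(\hbox{Tr}_{g'}T)g'\right|_{g'}\,.$$
The metric $g'$ is $\varepsilon$-Einstein exactly when $N_{g'}(Rc_{g'})>0$. The function $N_{g'}$ is Lipschitz, positively homogeneous and superadditive, and $N_{g'}(g')=5\varepsilon$.

Let $c_0>0$ be the minimum of $N_g(Rc_g)$. We have $g_s-g=O(\rho^{-4})$ for $\rho\ge2\rho_0$. So Lemma \ref{Lem3} gives a constant $C_0>0$ such that
$$N_{g_s}(Rc_{g_s})\ge c_0-C_0\rho^{-4}$$
in the tube. In the region $\rho\le2\rho_0$ this only uses that $Rc_{g_s}$ is bounded. The constant $C_0$ does not depend on $\delta$, $\theta$, $\kappa$ or $s$.

We choose first $\delta$ and then $\theta$ so small that $N_{g_s}(g_s+\mathcal{E})\ge\varepsilon$ in Lemma \ref{Lem4}. Then we let $\kappa=C_0/\varepsilon$. By Lemmas \ref{Lem3} and \ref{Lem4}, $Rc_{\tilde g_s}$ is bounded uniformly in $s$. Replacing $N_{\tilde g_s}$ by $N_{g_s}$ thus changes its value on $Rc_{\tilde g_s}$ by $o(1)$. Since $\rho\ge1$ and $\theta<4$, we get
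$$N_{\tilde g_s}(Rc_{\tilde g_s})\ge c_0-C_0\rho^{-4}+C_0\rho^{-\theta}+o(1)\ge c_0+o(1)$$
in the tube. Outside the tube $\tilde g_s=g$. Hence $\tilde g_s$ is $\varepsilon$-Einstein when $s$ is small.
\end{proof}

\section{Proof of Theorem \ref{BlockThm}}\label{ProofBlock}

The manifolds in (a) are Einstein with positive scalar curvature, so we only have to treat (b) and (c). Let $k\ge2$ be a prime power. We let
$$\Gamma=\left\{\hbox{diag}(\zeta_1,\zeta_2,\zeta_3)~:~\zeta_i^k=1\,,~\zeta_1\zeta_2\zeta_3=1\right\}\simeq\mathbb{Z}_k\oplus\mathbb{Z}_k$$
act on the round sphere $S^5\subset\mathbb{C}^3$. The orbifold $S^5/\Gamma$ is Einstein. Its singular set consists of the images $\gamma_1,\gamma_2,\gamma_3$ of the three coordinate circles. The isotropy group along $\gamma_i$ is $\Gamma_i=\{\zeta_i=1\}$, and the two other coordinates identify the normal cone with $C_k$. The normal holonomy is induced by a diagonal matrix, so it belongs to $\mathbb{T}$.

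\medskip We let $N_k$ be the manifold obtained by filling $\gamma_1$, $\gamma_2$ and $\gamma_3$ with $F_{k,1}$.

When $k=2^j\ge4$ we make a second construction. We fill $\gamma_1$ and $\gamma_2$ with $F_{k,1}$, and $\gamma_3$ with $F_{k/2,2}$. The map $f$ permutes the singular points of $F_{k/2,2}$ cyclically. The result is therefore an orientable orbifold with a single singular circle $\gamma'$, whose normal cone is $\mathbb{R}^4/\pm1$. We endow it with the metric given by Proposition \ref{GlueProp}.

The normal holonomy of $\gamma'$ lies in $SO(4)/\pm1$, and $\mathbb{T}$ is a maximal torus of this group. So we can identify the normal cone with $C_2$ in such a way that the holonomy belongs to $\mathbb{T}$. Composing with $(z_1,z_2)\mapsto(z_1,\overline z_2)$ gives a second identification with the same property and the opposite orientation. Filling $\gamma'$ with $F_{2,1}$ by means of these two identifications, we obtain two manifolds $N_k^+$ and $N_k^-$.

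By Proposition \ref{GlueProp}, for any given $\varepsilon>0$ these constructions produce $\varepsilon$-Einstein metrics on $N_k$, $N_k^+$ and $N_k^-$. It remains to identify the manifolds. The next two lemmas hold whatever choices are made in the fillings. Homology is taken with integer coefficients unless stated otherwise.

Let $U$ be the complement in $S^5/\Gamma$ of three open tubes around the $\gamma_i$. Each of our manifolds has the form
\begin{equation}\label{Decomp}
N=U\cup E_1\cup E_2\cup E_3\,.
\end{equation}
Here $E_i$ is the mapping torus of a diffeomorphism $f_i$ of a compact four-manifold $W_i$ with boundary $S^3/\Gamma_i$. On the boundary $f_i$ is isotopic to the identity, so $\partial E_i\simeq S^1\times S^3/\Gamma_i$. The manifold $W_i$ is a truncation of $F_{k,1}$, except for $W_3$ in $N_k^\pm$.

In that last case $\gamma'$ is transverse to the fibres of the mapping torus of $F_{k/2,2}$. By uniqueness of tubular neighborhoods, we may regard the filling of $\gamma'$ as made fibrewise. Then $W_3$ is obtained from a truncation of $F_{k/2,2}$ by replacing a neighborhood of each singular point by a truncation of $F_{2,1}$.

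\begin{lem}\label{Lem5} The manifolds $N_k$, $N_k^+$ and $N_k^-$ are simply connected, and their second homology group is $\mathbb{Z}_k\oplus\mathbb{Z}_k$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem5}] We proceed in three steps.

\medskip (1) {\it Each $W_i$ is simply connected, and $\det(1-f_i)=k$ on $H_2(W_i;\mathbb{Q})$.} The space $F_{l,\mu}$ retracts onto the preimage of an arc through the centers, which is a chain of $l-1$ two-spheres. So its underlying space is simply connected. We associate the difference of two centers to the sphere lying over an arc which joins them. This identifies $H_2(F_{l,\mu};\mathbb{Q})$ with the vectors of sum zero in $\mathbb{Q}^l$. The map $f$ commutes with the circle action, so it acts by the cyclic permutation. Its characteristic polynomial is $1+X+\dots+X^{l-1}$, and $\det(1-f)=l$. This proves the claim for $F_{k,1}$. It also shows that $f=-1$ on $H_2(F_{2,1};\mathbb{Q})$.

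In $N_k^\pm$, the manifold $W_3$ is simply connected by van Kampen's theorem. Moreover $H_2(W_3;\mathbb{Q})$ is the direct sum of $H_2(F_{k/2,2};\mathbb{Q})$ and of the span of the $k/2$ exceptional spheres. The monodromy permutes these spheres cyclically, and after $k/2$ steps it acts on each of them by $-1$. Its characteristic polynomial on their span is $X^{k/2}+1$. Hence $\det(1-f_3)=\frac k2\cdot2=k$.

\medskip (2) {\it The map $H_2(\partial E_i)\to H_2(E_i)$ is an isomorphism.} Let $\Lambda=H_2(W_i)$ and $\Lambda'=H_2(W_i,\partial W_i)$. These groups are free, and there is an exact sequence
$$0\to\Lambda\to\Lambda'\to H_1(\partial W_i)=\mathbb{Z}_k\to0\,.$$
Since $f_i$ acts trivially on $H_1(\partial W_i)$, we have $(1-f_i)\Lambda'\subset\Lambda$. By (1), both subgroups have index $k$ in $\Lambda'$, so they are equal. The groups $H_1(W_i)$ and $H_1(W_i,\partial W_i)$ vanish, and the Wang sequences give
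$$H_2(E_i)=\Lambda/(1-f_i)\Lambda\,,\qquad H_2(E_i,\partial E_i)=\Lambda'/(1-f_i)\Lambda'=\Lambda'/\Lambda\,.$$
The natural map from the first group to the second is thus zero. Hence $H_2(\partial E_i)=\mathbb{Z}_k$ maps onto $H_2(E_i)$, which has order $k$ by (1).

\medskip (3) {\it Conclusion.} The complement of three circles in $S^5$ is $2$-connected, and $\Gamma$ acts freely on it. So $\pi_1(U)=\Gamma$ and $H_2(U)=H_2(\Gamma)=\mathbb{Z}_k$. The map $\pi_1(\partial E_i)\to\pi_1(E_i)=\mathbb{Z}$ is onto, with kernel $\Gamma_i$. Therefore $\pi_1(N)$ is the quotient of $\Gamma$ by the subgroup generated by the $\Gamma_i$, and this quotient is trivial.

We now use the Mayer--Vietoris sequence of \eqref{Decomp}. By (2), the cokernel of
$$\bigoplus_iH_2(\partial E_i)\to H_2(U)\oplus\bigoplus_iH_2(E_i)$$
is isomorphic to $H_2(U)=\mathbb{Z}_k$. The kernel of the corresponding map in degree one is the kernel of the surjection $\Gamma_1\oplus\Gamma_2\oplus\Gamma_3\to\Gamma$, which has order $k$. So $H_2(N)$ has order $k^2$ and contains an element of order $k$. Its order is a square, so Barden's theorem gives $H_2(N)=T\oplus T$ with $T$ of order $k$. Then $T$ contains an element of order $k$, and $T=\mathbb{Z}_k$.
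\end{proof}

\begin{lem}\label{Lem6} The manifold $N_k$ is spin. At least one of $N_k^+$ and $N_k^-$ is not spin.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem6}] The inclusion $\Gamma\subset SU(3)$ defines a spin structure on the cone over $U$, and hence on $U$. On $\partial W_i=S^3/\Gamma_i$ it induces the spin structure defined by $\Gamma_i\subset SU(2)$. In the case of $N_k$, this one extends over $W_i$, because the hyperk\"ahler structure of $F_{k,1}$ is asymptotic to that of $C_k$.

Since $W_i$ is simply connected, $H^2(E_i;\mathbb{Z}_2)$ injects into $H^2(W_i;\mathbb{Z}_2)$, so $E_i$ is spin. The two spin structures induced on $\partial E_i$ by $U$ and by $E_i$ agree on the fibre. They thus differ by a class pulled back from the base circle. Such a class extends over $E_i$, and we can modify the spin structure of $E_i$ so that the two agree. Hence $N_k$ is spin.

The manifolds $N_k^+$ and $N_k^-$ have in common the complement $N^0$ of a tube around $\gamma'$. We claim that $N^0$ is simply connected. We have $N^0=U\cup E_1\cup E_2\cup E_3^0$, where $E_3^0$ is a bundle over the circle. Its fibre $W^0$ is a truncation of $F_{k/2,2}$ with neighborhoods of the singular points removed. This is a circle bundle over a simply connected domain of $\mathbb{R}^3$. So $\pi_1(W^0)$ is generated by an orbit of the circle action, which we can take in the outer boundary $S^3/\Gamma_3$. It follows that $\pi_1(\partial E_3)\to\pi_1(E_3^0)$ is onto. Therefore $\pi_1(N^0)$ is a quotient of $\Gamma/\langle\Gamma_1,\Gamma_2\rangle$, which is trivial. In particular, once oriented, $N^0$ has at most one spin structure.

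Suppose that $N_k^+$ and $N_k^-$ are both spin. The boundary of $N^0$ is a bundle over $\gamma'$ with fibre $\mathbb{RP}^3$. In $N_k^\pm$ this fibre bounds a truncated Eguchi--Hanson space $Y^\pm$, whose second Betti number is $1$. We orient $Y^+$ and $Y^-$ so that they induce the same orientation on $\mathbb{RP}^3$. By the choice of the two identifications, one of them has signature $1$ and the other has signature $-1$. The spin structure induced by $N^0$ on $\mathbb{RP}^3$ extends over both. Hence $Y^+\cup(-Y^-)$ is a closed smooth spin four-manifold of signature $\pm2$. This contradicts Rokhlin's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BlockThm}] By Lemmas \ref{Lem5} and \ref{Lem6} and the classification, $N_k$ is diffeomorphic to $M_k$. When $k=2^j$, any two nonzero homomorphisms $\mathbb{Z}_k\oplus\mathbb{Z}_k\to\mathbb{Z}_2$ differ by an automorphism of $\mathbb{Z}_k\oplus\mathbb{Z}_k$. So for $j\ge2$ a non-spin manifold among $N_k^+$ and $N_k^-$ is diffeomorphic to $X_j$. Since $\varepsilon>0$ was arbitrary in the construction, the theorem follows.
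\end{proof}

\section{Proof of Theorems \ref{MainThm} and \ref{PinchThm}}\label{ProofMain}

\begin{proof}[Proof of Theorem \ref{PinchThm}] We use Theorems A and B of Hoelzel \cite{Hoe} in the following form. Let $\mathcal{C}$ be an open convex $O(n)$-invariant cone of algebraic curvature operators which contains the curvature operator of $S^{n-1}\times\mathbb{R}$, with $n\ge3$. If two closed $n$-manifolds carry metrics whose curvature lies in $\mathcal{C}$ at every point, then so does their connected sum.

Let $\mathcal{C}$ be the set of algebraic curvature operators in dimension five which satisfy \eqref{Pinch}. It is an open convex $O(5)$-invariant cone. Taking the trace of \eqref{Pinch} shows that its elements have positive scalar curvature. It contains the curvature operator of $S^4\times\mathbb{R}$, whose Ricci eigenvalues are $(3,3,3,3,0)$. A $\frac1{20}$-Einstein metric satisfies $Rc_g<\frac14S_gg$. So by Theorem \ref{BlockThm}, every manifold in (a), (b), (c) has a metric with curvature in $\mathcal{C}$. Since $M$ is a connected sum of such manifolds, it has one too.
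\end{proof}

The passage to the Paneitz operator is made by the following lemma.

\begin{lem}\label{Lem7} Let $(M,g)$ be a closed five-manifold satisfying \eqref{Pinch} with $\varepsilon=\frac1{40}$. Then $\sigma_2(g)>0$ and $P_g$ is coercive.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem7}] From the definitions,
\begin{equation}\label{Algebra}
2\sigma_2(g)=\frac19\left(\frac5{16}S_g^2-|Rc_g|^2\right),\qquad 2J_gg-4Sch_g=\frac43\left(\frac5{16}S_gg-Rc_g\right).
\end{equation}
The second tensor is positive since $\frac14+\frac1{40}<\frac5{16}$. The tensor $T=(\frac14+\varepsilon)S_gg-Rc_g$ is positive, with trace $(\frac14+5\varepsilon)S_g$. So $|T|<(\frac14+5\varepsilon)S_g$, and
\begin{equation*}
\begin{split}
|Rc_g|^2&=5\left(\frac14+\varepsilon\right)^2S_g^2-2\left(\frac14+\varepsilon\right)\left(\frac14+5\varepsilon\right)S_g^2+|T|^2\\
&<\left(\frac14+2\varepsilon+20\varepsilon^2\right)S_g^2=\frac5{16}S_g^2\,.
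\end{split}
\end{equation*}
By \eqref{Algebra}, $\sigma_2(g)>0$. Next we integrate by parts the term $\Delta_gJ_g$ in \eqref{DefP}, using that $\Delta_gu^2=2u\Delta_gu-2|\nabla u|^2$. This gives
\begin{equation*}
\begin{split}
\int_MuP_gu\,dv_g&=\int_M\left(\Delta_gu+\frac12J_gu\right)^2dv_g+2\int_M\sigma_2(g)u^2dv_g\\
&\hskip.4cm+\int_M\left(2J_gg-4Sch_g\right)(\nabla u,\nabla u)dv_g\,.
\end{split}
\end{equation*}
The last two integrals control $\Vert u\Vert_{H^1}^2$. Together with the first one they control $\Vert u\Vert_{H^2}^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}] Let $g_1$ be the metric given by Theorem \ref{PinchThm} with $\varepsilon=\frac1{40}$. Its Yamabe invariant is positive. By Lemma \ref{Lem7}, $P_{g_1}$ is coercive and $\sigma_2(g_1)>0$.

By M.~Li \cite[Theorem 1.1]{MLi}, see also Hang \cite{Han}, a conformal class in dimension $n\ge5$ with positive Yamabe invariant and coercive Paneitz operator contains a metric with positive scalar curvature and positive $Q$-curvature. By Gursky and Malchiodi \cite[Proposition C and Theorem D]{GurMal}, such a metric has a positive Green's function for its Paneitz operator, and is conformal to a metric $g$ with $S_g>0$ and $Q_g$ a positive constant. Coercivity and positivity of the Green's function are conformally invariant. This proves (i) and (ii).

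By Sheng, Trudinger and Wang \cite{SheTruWan}, a metric with positive scalar curvature and positive $\sigma_2$ on a closed five-manifold is conformal to one with positive scalar curvature and $\sigma_2\equiv1$. Applied to $g_1$, this proves (iii).

Finally, by G.~Li \cite{GLi} and Y.Y.~Li and Xiong \cite{LiXio}, the positive solutions of \eqref{CritEqt} form a compact set in $C^4$ on any closed five-manifold with $S_g>0$ and $Q_g>0$ which is not conformally diffeomorphic to the round sphere. This gives the last assertion.
\end{proof}

\end{document}
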